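# Simultaneous Extension of Operators on $H^p$ Spaces of Several Variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pisier proved that if an operator on $H^\infty$ of the disc has one extension bounded from $L^1$ to $L_1(\mu)$, of norm $C_1$, and another bounded from $L^\infty$ to $L_\infty(\mu)$, of norm $C_\infty$, then a single extension $\tilde u$ has both properties. We prove this on every smoothly bounded strictly pseudoconvex domain in $\mathbb C^n$, in particular on the ball, with the bounds
$$\|\tilde u: L^\infty\to L_\infty(\mu)\|\le(1+\varepsilon)C_\infty,\qquad \|\tilde u: L^1\to L_1(\mu)\|\le C\varepsilon^{-N}C_1 .$$
The same holds for regular operators on $L^p$. One cannot take $\varepsilon=0$. We also show that the theorem is false on the polydisc in dimension $n\ge4$. There the couple $(H^1,H^\infty)$ is not $K$-closed, and $H^p$ is not an interpolation space for it when $1<p<\infty$.

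## Introduction

Let $D\subset\mathbb C^n$, $n\ge 1$, be a bounded strictly pseudoconvex domain with $C^\infty$ boundary $S$. We write $\sigma$ for the normalized surface measure, $dV$ for the volume, and $L^p$ for $L^p(S,\sigma)$. Boundary values identify the Hardy space $H^p=H^p(D)$ with a closed subspace of $L^p$, and $H^1\cap L^p=H^p$ for $1\le p\le\infty$. See [S] for these spaces and [BL] for interpolation. The unit disc is denoted by $\mathbb D$. The letters $c,C$ stand for positive constants depending only on the domain and the exponents.

If $u$ maps a subspace of $L^p$ into $L_p(\mu)$, its regular norm $\|u\|_{r,p}$ is the least constant such that, for all finite families $(f_i)$ in its domain,
$$\big\|\sup_i|uf_i|\big\|_{L_p(\mu)}\le\|u\|_{r,p}\,\big\|\sup_i|f_i|\big\|_p .$$
It is also the least regular norm of an extension of $u$ to $L^p$ ([L] for $p=1$, [P2] in general). For operators from $L^1$ to $L_1(\mu)$ it is the usual norm. A couple of subspaces is called $K$-closed when its $K$-functional is equivalent, uniformly in the parameter, to that of the ambient couple.

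Our starting point is the main theorem of [P1].

**Theorem 0.1** (Pisier). *Let $D=\mathbb D$. If $u:H^\infty\to L_\infty(\mu)$ has norm $C_\infty$ and $\|u\|_{r,1}\le C_1$, then $u$ has an extension with norm at most $CC_\infty$ from $L^\infty$ to $L_\infty(\mu)$ and at most $CC_1$ from $L^1$ to $L_1(\mu)$.*

When $\mu$ is a point mass, this is the dual form of Jones' theorem [J] that $(H^1,H^\infty)$ is $K$-closed. On the disc, Theorem 0.1 has become part of a general theory of lattice-valued Hardy spaces ([KX1], [K], [R1]). Like the original proof, that theory rests on outer functions.

In several variables, the closest results we know concern the scalar couple $(H^1,H^\infty)$. It is $K$-closed on the ball by Bourgain's method ([B], [KX2]; see [R2] and [Mo] for recent developments). Kislyakov and Xu [KX2] proved the same on the bidisc. The case of $\mathbb D^n$, $n\ge3$, is a well known problem, recorded for instance in [Ba].

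Bourgain's method needs the Szegő projection to be bounded on one of the two spaces considered. Theorem 0.1 concerns the couple $(\ell_1(L^\infty),L^1(\ell_\infty))$, and the projection is unbounded on both spaces. To our knowledge the theorem has not been obtained for any domain of dimension $n\ge2$.

Theorem 1 below proves it for all $D$, with $1+\varepsilon$ in place of the first constant. Theorem 4 answers the polydisc problem negatively for $n\ge4$. Proposition 5 shows that Jones' theorem for the complex method, unlike Theorem 0.1, fails on the ball.

We need three classical facts. We write $a\cdot b=\sum a_jb_j$ and $r'=(\partial r/\partial w_j)_j$.

**(a)** There are a smooth defining function $r$ for $D=\{r<0\}$ and a smooth $\mathbb C^n$-valued map $P(w,z)$ near $\overline D\times\overline D$, holomorphic in $z$, such that $P(w,w)=r'(w)$ and the function $v(w,z)=P(w,z)\cdot(w-z)-r(w)$ satisfies
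$$2\,\mathrm{Re}\,v(w,z)\ge -r(w)-r(z)+c|w-z|^2\qquad(w,z\in\overline D).\tag{0.1}$$
For a strictly convex domain one takes $r$ with positive definite real Hessian and $P=r'(w)$. The general case follows by pulling back under Fornæss' embedding into a strictly convex domain [F], and applying Hefer's lemma to the embedding. For the ball, $v(w,z)=1-\bar w\cdot z$.

**(b)** Put $D_t=\{r<-t\}$. For $\xi\in S$ and small $t\ge0$, let $\xi_t$ be the point near $\xi$ on the inner normal with $r(\xi_t)=-t$. For some $t_0>0$, the pairs $(\xi,t)\in S\times[0,t_0]$ are smooth coordinates on $\overline D\setminus D_{t_0}$, in which $dV\approx d\sigma\,dt$.

On $S\times S$, the function $|v|$ is equivalent to the usual nonisotropic quasi-distance of [S]. By [MS] there is an equivalent quasi-distance $\rho$ such that $\rho^\gamma$ is a metric for some $0<\gamma\le1/2$. The balls $Q(\xi,t)=\{\rho(\xi,\cdot)<t\}$ have measure $\approx t^n$ for $t\le\max\rho$. By (0.1) and the smoothness of $v$,
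$$|v(\xi_t,\zeta_s)|\approx t+s+\rho(\xi,\zeta).\tag{0.2}$$

**(c)** Let $M$ and $M_0$ be the uncentered maximal operators on $S$ for the balls $Q$ and for Euclidean balls. Both are of weak type $(1,1)$ and bounded on $L^q$ for $q>1$. If a plurisubharmonic function $\varphi\ge0$ is majorized by the Poisson integral of $h\ge0$, then $\varphi(\xi_t)\le CMM_0h(\zeta)$ whenever $0<t\le t_0$ and $\rho(\xi,\zeta)\le t$. This is Stein's admissible maximal inequality [S].

Suppose that $f\in H^1$ and $|f|\le\lambda+g$ on $S$, with $\lambda\ge 0$ constant and $g\ge0$. Then we may take $\varphi=(|f|^{1/2}-\lambda^{1/2})_+$ and $h=g^{1/2}$, which gives
$$|f(\xi_t)|^{1/2}\le\lambda^{1/2}+CMM_0(g^{1/2})(\zeta)\qquad(0<t\le t_0,\ \rho(\xi,\zeta)\le t).\tag{0.3}$$

The next statement contains a standard reproducing formula of Bergman type, together with a comparison of the kernels of $D$ and $D_t$.

**Proposition 0.2.** *There are kernels $B_t(w,z)$, $0\le t\le t_0$, holomorphic in $z\in D_t$, and a number $0<t_1<t_0/3$, with the following properties.*

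(i) *For $f\in H^1$ and $z\in D_t$, $\ f(z)=\int_{D_t}f(w)B_t(w,z)\,dV(w)$.*

(ii) *$|B_0(w,z)|\le C|v(w,z)|^{-n-1}$.*

(iii) *For $\zeta\in S$, $0<s\le t_1$, $0\le t\le t_1$ and $w\in D_t$,*
$$|B_t(w,\zeta_{s+2t})-B_0(w,\zeta_s)|\le Ct\,|v(w,\zeta_s)|^{-n-3/2}.$$

**Proof:** Let $\pi=\sum P_j\,dw_j$ and $\omega=c_n\,\pi\wedge(\bar\partial_w\pi)^{n-1}$. On $\partial D_t$ we have $P\cdot(w-z)=v-t$. By (0.1), $v-t\neq0$ for $w\in\overline{D_t}$ and $z\in D_t$. With the proper constant $c_n$, the Cauchy–Fantappiè formula gives $f(z)=\int_{\partial D_t}f\,(v-t)^{-n}\omega$ for $t>0$. Stokes' theorem now yields (i) with
$$B_t=\frac{\alpha_0}{(v-t)^n}+\frac{\alpha_1}{(v-t)^{n+1}},\qquad \alpha_0\,dV=\bar\partial_w\omega,\quad \alpha_1\,dV=-n\,\bar\partial_wv\wedge\omega .$$
The functions $\alpha_0,\alpha_1$ are smooth on $\overline D\times\overline D$, holomorphic in $z$, and independent of $t$. This proves (ii). The case $t=0$ of (i) follows by dominated convergence, since $H^1\subset L^1(dV)$.

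For (iii), let $\dot\zeta_s=d\zeta_s/ds$. This vector is a real multiple of $\overline{r'(\zeta)}$, so differentiating $r(\zeta_s)=-s$ gives $r'(\zeta)\cdot\dot\zeta_s=-\frac12+O(s)$. The gradient of $v$ in $z$ is $-r'(z)+O(|w-z|)$. Hence
$$\frac{d}{ds}v(w,\zeta_s)=\tfrac12+O(|w-\zeta_s|+s).$$
Write $v=v(w,\zeta_s)$. For $w\in D_t$, (0.1) gives $2|v|\ge t+s+c|w-\zeta_s|^2$. Integrating from $s$ to $s+2t$, we obtain
$$\big|\big(v(w,\zeta_{s+2t})-t\big)-v\big|\le Ct|v|^{1/2}\le Ct^{1/2}|v|\le|v|/2$$
if $t_1$ is small. The functions $\alpha_0,\alpha_1$ change by $O(t)$ between the two points. The mean value theorem gives (iii). q.e.d.

## Main results

**Theorem 1.** *Let $1\le p<\infty$, $0<\varepsilon\le1$, and let $(\Omega,\mu)$ be any measure space. Suppose that $u:H^\infty(D)\to L_\infty(\mu)$ has norm $C_\infty$ and that $\|u\|_{r,p}\le C_p$. Then $u$ has an extension $\tilde u:L^\infty\to L_\infty(\mu)$ such that*
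$$\|\tilde u:L^\infty\to L_\infty(\mu)\|\le(1+\varepsilon)C_\infty,\qquad \|\tilde u\|_{r,p}\le C\varepsilon^{-N}C_p .$$
*Here $N$ depends only on $D$, and $C$ only on $D$ and $p$.*

We deduce the theorem from a truncation lemma, whose proof is postponed. The essential point is that the majorant $G$ depends neither on $f$ nor on $\lambda$.

**Lemma 2.** *Let $1\le p<\infty$, $0<\varepsilon\le1$ and $0\le g\in L^p$. There is $G\in L^p$, with $\|G\|_p\le C\varepsilon^{-N}\|g\|_p$, having the following property. Whenever $\lambda\ge0$ and $f\in H^p$ satisfy $|f|\le\lambda+g$ a.e. on $S$, there is $a\in H^\infty$ such that*
$$|a|\le(1+\varepsilon)\lambda\quad\text{and}\quad|f-a|\le G\qquad\text{a.e. on }S.$$
*For fixed $\varepsilon$, $g$ and $\lambda$, the map $f\mapsto a$ is the restriction of a linear map.*

**Proof of Theorem 1:** We follow the Hahn–Banach scheme of [P1] and [P2]. The range of $u$ is separable in $L_p(\mu)$, so we may assume that $\mu$ is $\sigma$-finite. Let $\mathcal V$ be the space of integrable simple functions on $\Omega$, and let $\kappa=C\varepsilon^{-N}$ be the constant of Lemma 2. For $F\in\mathcal V\otimes L^\infty$ put
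$$|||F|||=\inf\big\{(1+\varepsilon)C_\infty\|\lambda\|_1+\kappa C_p\|\beta\|_{p'}\|g\|_p\big\},$$
the infimum being over nonnegative $\lambda,\beta\in\mathcal V$ and $g\in L^p$ such that $|F|\le\lambda\otimes1+\beta\otimes g$.

This is a seminorm. For $p>1$, normalize two pairs so that $\|\beta_i\|_{p'}^{p'}=\|g_i\|_p^p$, and use
$$\beta_1g_1+\beta_2g_2\le(\beta_1^{p'}+\beta_2^{p'})^{1/p'}(g_1^p+g_2^p)^{1/p}.$$
For $p=1$, normalize by $\|\beta_i\|_\infty=1$ and use $\max(\beta_1,\beta_2)(g_1+g_2)$.

Define a linear form on $\mathcal V\otimes H^\infty$ by $\ell(\varphi\otimes f)=\int\varphi\,u(f)\,d\mu$. We claim that $|\ell(F)|\le|||F|||$. Given $\lambda,\beta,g$ as above, write $F=\sum1_{A_i}\otimes f_i$, where the $A_i$ are disjoint sets of positive measure on which $\lambda,\beta$ take constant values $\lambda_i,\beta_i$. Then $|f_i|\le\lambda_i+\beta_ig$. There are $a_i\in H^\infty$ with
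$$|a_i|\le(1+\varepsilon)\lambda_i,\qquad|f_i-a_i|\le\beta_iG .$$
Indeed, take $a_i=f_i$ if $\beta_i=0$, and otherwise apply Lemma 2 to $f_i/\beta_i$. Consequently
$$|\ell(F)|\le(1+\varepsilon)C_\infty\|\lambda\|_1+\int\beta\sup_{\beta_i\neq0}\Big|u\Big(\frac{f_i-a_i}{\beta_i}\Big)\Big|\,d\mu\le(1+\varepsilon)C_\infty\|\lambda\|_1+C_p\|\beta\|_{p'}\|G\|_p .$$
This proves the claim.

Extend $\ell$ to $\mathcal V\otimes L^\infty$ with the same bound. Since $|\ell(\varphi\otimes f)|\le(1+\varepsilon)C_\infty\|\varphi\|_1\|f\|_\infty$, the formula $\int\varphi\,\tilde u(f)\,d\mu=\ell(\varphi\otimes f)$ defines an extension of $u$ satisfying the first estimate. If the $\varphi_i\in\mathcal V$ have disjoint supports, then
$$\Big|\sum_i\int\varphi_i\,\tilde u(f_i)\,d\mu\Big|\le\kappa C_p\Big\|\sum_i|\varphi_i|\Big\|_{p'}\big\|\sup_i|f_i|\big\|_p .$$
This gives the second estimate by duality. q.e.d.

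Lemma 2 comes from iterating an approximate truncation, which raises the level slightly and makes the excess much smaller. This iteration is modelled on S. Müller's sharp truncation of gradients [Mü].

**Lemma 3.** *Let $1\le p<\infty$, $0<\delta\le1$ and $0\le g\in L^p$. There are nonnegative $g',G'\in L^p$ with*
$$\|g'\|_p\le\delta\|g\|_p,\qquad\|G'\|_p\le C\delta^{-N}\|g\|_p,$$
*having the following property. Whenever $\lambda\ge0$ and $f\in H^p$ satisfy $|f|\le\lambda+g$, there is $a\in H^p$, depending linearly on $f$, such that*
$$|a|\le(1+3\delta)\lambda+g',\qquad|f-a|\le G'.$$

**Proof of Lemma 2:** Put $\delta_i=2^{-i}\varepsilon/12$ for $i\ge0$, and $g_0=g$. Let $g_{i+1}$ and $G_i$ be the two functions which Lemma 3 associates with $g_i$ and $\delta_i$. Then $\|g_i\|_p\le2^{-i(i-1)/2}\|g\|_p$, so $G=\sum G_i$ satisfies
$$\|G\|_p\le C\varepsilon^{-N}\sum_i2^{iN-i(i-1)/2}\|g\|_p\le C\varepsilon^{-N}\|g\|_p .$$
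Start from $f_0=f$ and $\lambda_0=\lambda$, and put $\lambda_{i+1}=(1+3\delta_i)\lambda_i$. Lemma 3 produces $f_i\in H^p$ with $|f_i|\le\lambda_i+g_i$ and $|f_i-f_{i+1}|\le G_i$. We have $\lambda_i\le e^{\varepsilon/2}\lambda\le(1+\varepsilon)\lambda$. The $f_i$ converge in $H^p$, and their limit $a$ has the required properties. q.e.d.

**Proof of Lemma 3:** We will remove from $D$ a region under a graph of small slope $\eta$, and integrate $f$ against $B_0$ over the rest. The number $\eta\in(0,1)$, with $\eta^2\le t_1$, is chosen at the end. The constants $C$ do not depend on $\eta$ or $\delta$. Put $\nu=n/\gamma\ge2n$.

*Step 1: the graphs.* Let $W=C\delta^{-1}\big(MM_0(g^{1/2})\big)^2$. Since $2p>1$, we have $\|W\|_p\le C\delta^{-1}\|g\|_p$. If the constant in $W$ is large enough, squaring (0.3) shows that all $\lambda,f$ as in the statement satisfy
$$|f(\xi_t)|\le(1+\delta)\lambda+W(\zeta)\qquad(0<t\le t_0,\ \rho(\xi,\zeta)\le t).\tag{1}$$
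For $j\in\mathbb Z$ let $E_j=\{W>2^j\}$. Then
$$\sum_j2^j1_{E_j}\le2W,\qquad\sum_j2^{jp}\sigma(E_j)\le2\|W\|_p^p.\tag{2}$$
Let $J=\{j:\sigma(E_j)\le c_0\eta^{2n}\}$, where $c_0<1$ is a small constant. If $j\in J$, all larger integers are in $J$. For $j\in J$ define
$$h_j(\xi)=\inf_{\zeta\notin E_j}\rho(\xi,\zeta),\qquad \tau_j(\zeta)^\gamma=\sup_{\xi\in S}\big(h_j(\xi)^\gamma-\eta\,\rho(\xi,\zeta)^\gamma\big).$$
Since $Q(\xi,h_j(\xi))\subset E_j$, we have $h_j\le C\sigma(E_j)^{1/n}$. We fix $c_0$ so that this is at most $\eta^2$. Then
$$h_j\le\tau_j\le\eta^2,\qquad\tau_{j+1}\le\tau_j,\qquad|\tau_j(\xi)^\gamma-\tau_j(\zeta)^\gamma|\le\eta\,\rho(\xi,\zeta)^\gamma.\tag{3}$$
The set $O_j=\{\tau_j>0\}$ is the union of the balls $Q(\xi,\eta^{-1/\gamma}h_j(\xi))$. Hence $M1_{E_j}\ge c\eta^\nu$ on $O_j$, and the weak type inequality gives
$$\sigma(O_j)\le C\eta^{-\nu}\sigma(E_j).\tag{4}$$

Write $\rho=\rho(\xi,\zeta)$ and put
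$$A_j(\xi,\zeta)=\frac{\tau_j(\xi)^{1-\gamma}}{(\tau_j(\xi)+\rho)^{n+1-\gamma}},$$
with $A_j=0$ if $\xi\notin O_j$. Suppose that $\tau_j(\zeta)\le\tau_j(\xi)$. Then (3) gives
$$\tau_j(\xi)-\tau_j(\zeta)\le\gamma^{-1}\eta\,\tau_j(\xi)^{1-\gamma}\rho^\gamma,\qquad \tau_j(\xi)+\rho\le C(\tau_j(\zeta)+\rho),$$
and therefore
$$\int_{\tau_j(\zeta)}^{\tau_j(\xi)}\frac{dy}{(y+\rho)^{n+1}}\le C\eta\,A_j(\xi,\zeta).\tag{5}$$
Summation over dyadic annuli about $\xi$ shows that, for $\psi\ge0$,
$$\int_SA_j(\xi,\zeta)\psi(\zeta)\,d\sigma(\zeta)\le C\,1_{O_j}(\xi)\,M\psi(\xi).\tag{6}$$

We introduce the Marcinkiewicz-type functions
$$\chi_j(\zeta)=1_{O_j}(\zeta)+\int_SA_j(\xi,\zeta)\,d\sigma(\xi),\qquad U(\zeta)=\sum_{j\in J}2^j\int_{E_j}A_j(\xi,\zeta)\,d\sigma(\xi).$$
They are estimated by the duality argument of [FS]. By (6) and (2),
$$\int U\psi\,d\sigma\le C\int W\,M\psi\,d\sigma,\qquad \int\chi_j\psi\,d\sigma\le C\int_{O_j}M\psi\,d\sigma .$$
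Since $M$ is bounded on $L^{q'}$ for $1\le q<\infty$, these bounds and (4) give
$$\|U\|_p\le C\|W\|_p,\qquad\|\chi_j\|_q^q\le C(q)\,\eta^{-\nu}\sigma(E_j)\quad(1\le q<\infty).\tag{7}$$
None of the sets or functions defined in this step depends on $f$ or $\lambda$.

*Step 2: the function $a$.* For $\lambda>0$, choose $k$ with $2^k\le\delta\lambda<2^{k+1}$. If $\lambda=0$ or $k\notin J$, we take $a=0$. By (2) and the definition of $J$, we then have
$$|f-a|\le g+\lambda\le g+C\delta^{-1}\eta^{-\nu}\|W\|_p.\tag{8}$$

Suppose now that $k\in J$, and put $L=(1+2\delta)\lambda\le6\delta^{-1}2^k$. For $0<y\le t_0$ we have
$$|f(\xi_y)|\le L+\sum_{j\ge k}2^j\,1_{\{y\le h_j(\xi)\}}.\tag{9}$$
Indeed, let $i\ge k$ be the first index with $h_i(\xi)<y$. It exists because $\sigma(E_j)\to0$. By (1),
$$|f(\xi_y)|\le(1+\delta)\lambda+2^i=(1+\delta)\lambda+2^k+\sum_{k\le j<i}2^j,$$
which gives (9).

Let $\tau=\tau_k$ and $\Gamma=\{\xi_y:0<y\le\tau(\xi)\}$. By (9), (3) and the maximum principle in $D_{t_0}$,
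$$|f|\le L\quad\text{on }D\setminus\Gamma.\tag{10}$$
We define the holomorphic function
$$a(z)=\int_{D\setminus\Gamma}f(w)B_0(w,z)\,dV(w).$$
Fix $\zeta\in S$ and $0<s\le t_1$, and let $t=\tau(\zeta)$. By Proposition 0.2 (i),
$$a(\zeta_s)-f(\zeta_{s+2t})=\int_D(1_{D\setminus\Gamma}-1_{D_t})\,f\,B_0(\cdot,\zeta_s)\,dV+\int_{D_t}f\,\big(B_0(\cdot,\zeta_s)-B_t(\cdot,\zeta_{s+2t})\big)\,dV .$$
The first integrand is supported on the points $\xi_y$ with $y$ between $\tau(\zeta)$ and $\tau(\xi)$. By (ii) and (0.2), the first integral is at most $CI(\zeta)$ in modulus, where
$$I(\zeta)=\int_S\bigg|\int_{\tau(\zeta)}^{\tau(\xi)}\frac{|f(\xi_y)|\,dy}{(y+\rho(\xi,\zeta))^{n+1}}\bigg|\,d\sigma(\xi).$$

The second integral vanishes if $t=0$. Otherwise we use (iii). On $D_t$ we have $t|v|^{-1/2}\le C$, so the part over $D_t\cap\Gamma$ is again at most $CI(\zeta)$. By (10) and (0.2), the part over $D_t\setminus\Gamma$ is at most
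$$CLt\Big(1+\int_t^{t_0}y^{-3/2}dy\Big)\le CLt^{1/2}\le C\eta L .$$
Altogether,
$$|a(\zeta_s)-f(\zeta_{s+2\tau(\zeta)})|\le CI(\zeta)+C\eta L\,1_{O_k}(\zeta).\tag{11}$$

*Step 3: the estimate of $I$.* Insert (9) into $I(\zeta)$, and consider first the constant term $L$. Where $\tau(\xi)\ge\tau(\zeta)$ we use (5). Where $\tau(\xi)<\tau(\zeta)$ we use (5) with $\xi,\zeta$ interchanged, followed by (6) with $\psi=1$. This term contributes at most $C\eta L\chi_k(\zeta)$.

In the term of index $j\ge k$, only points with $\xi\in E_j$ and $y\le h_j(\xi)\le\tau_j(\xi)\le\tau(\xi)$ occur. Since $y$ lies between $\tau(\zeta)$ and $\tau(\xi)$, this forces $y\ge\tau(\zeta)\ge\tau_j(\zeta)$, apart from an endpoint. Thus $\tau_j(\zeta)\le y\le\tau_j(\xi)$. By (5), the term contributes at most $C\eta\,2^j\int_{E_j}A_j(\xi,\zeta)\,d\sigma(\xi)$.

Summing over $j$ and returning to (11), we find a constant $C_0$ such that
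$$|a(\zeta_s)-f(\zeta_{s+2\tau(\zeta)})|\le C_0\,\eta\,\big(\delta^{-1}2^k\chi_k(\zeta)+U(\zeta)\big).\tag{12}$$

*Step 4: the majorants.* Define
$$g'=C_0\eta\,U+\sup_{j\in J}2^j\big(C_0\eta\delta^{-1}\chi_j-1\big)_+ .$$
The point $\zeta_{s+2\tau(\zeta)}$ is outside $\Gamma$. Hence (10) and (12) give, for all $0<s\le t_1$,
$$|a(\zeta_s)|\le L+2^k+g'(\zeta)\le(1+3\delta)\lambda+g'(\zeta).\tag{13}$$
Take $q=p+\nu$. Since $(x-1)_+^p\le x^q$ for $x\ge0$, (7) and (2) yield
$$\sum_{j\in J}2^{jp}\big\|(C_0\eta\delta^{-1}\chi_j-1)_+\big\|_p^p\le C\eta^{q-\nu}\delta^{-q}\|W\|_p^p=C\eta^p\delta^{-q}\|W\|_p^p .$$
As $q/p\le1+\nu$, it follows that $\|g'\|_p\le C\eta\,\delta^{-2-\nu}\|g\|_p$. We choose $\eta=c\,\delta^{3+\nu}$, with $c$ so small that $\eta^2\le t_1$ and $\|g'\|_p\le\delta\|g\|_p$. Then (13) shows that $a\in H^p$ and gives the required bound for $|a|$.

Finally, let $s\to0$ in (12). For almost every $\zeta\notin O_k$, the value $f(\zeta_{s+2\tau(\zeta)})$ tends to $f(\zeta)$. On $O_k$ it differs from $f(\zeta)$ by at most $g(\zeta)+2L$. Together with (8), this shows that in every case
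$$|f-a|\le G':=g+CU+C\delta^{-1}\sup_{j\in J}2^j\chi_j+C\delta^{-1}\eta^{-\nu}\|W\|_p .$$
By (2) and by (7) with $q=p$, we have $\|G'\|_p\le C\delta^{-2}\eta^{-\nu}\|g\|_p$. This proves the lemma with $N=2+\nu(\nu+3)$, and completes the proof of Theorem 1. q.e.d.

**Remarks.** (i) Let $X$ be a finite-dimensional normed space, and let $f\in H^p(D;X)$ satisfy $\|f\|_X\le\lambda+g$. Apply the linear map of Lemma 2 to the functions $x^*f$ with $\|x^*\|\le1$. We obtain a holomorphic $a$ with $\|a\|_X\le(1+\varepsilon)\lambda$ and $\|f-a\|_X\le G$. Thus $(H^p(D;X),H^\infty(D;X))$ is $K$-closed, with a constant independent of $X$.

(ii) Theorem 1 fails for $\varepsilon=0$, whatever the second constant, already when $D=\mathbb D$, $p=1$ and $\Omega$ is a point. Let $F=\log\frac2{1-z}$, $k=\mathrm{Re}\,F\ge0$ and $u(f)=\int fk\,d\sigma$. Then $C_\infty=\int k\,d\sigma=\log2$. Moreover,
$$u(f)=f(0)\log2-i\int f\,\mathrm{Im}\,F\,d\sigma,$$
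so $u$ is bounded on $H^1$. A norm-preserving extension which is bounded on $L^1$ would have a bounded density $\tilde k$ with $\|\tilde k\|_1=\int\tilde k\,d\sigma$. Then $k-\tilde k$ would be real and would annihilate $H^\infty$, so $k=\tilde k$. But $k$ is unbounded.

We turn to the polydisc, where $L^p$ refers to the torus $\mathbb T^n$. For the infinite-dimensional torus, Andersson [A] recently proved that $H^p$ is never an interpolation space between two other spaces of the scale, using rank-one operators and tensor powers. With the endpoint $H^\infty$, four variables are enough. The example is built on Bohr's classical configuration of rectangles of equal area through a point.

**Theorem 4.** *Let $n\ge4$ and $1\le q<p<\infty$. Then $H^p(\mathbb D^n)$ is not an interpolation space for the couple $(H^q(\mathbb D^n),H^\infty(\mathbb D^n))$, and this couple is not $K$-closed in $(L^q,L^\infty)$. The analogue of Theorem 1 with exponent $q$ fails on $\mathbb D^n$ for every choice of the two constants, even when $\Omega$ is a point.*

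**Proof:** Fix $m\ge1$. For $f$ holomorphic in $\mathbb D^n$, let $F(x,y)=f(x,x,y,y,0,\dots,0)$, and let $c_i$ be the Taylor coefficient of $x^{2^i}y^{2^{m-i}}$ in $F$. Put
$$\Lambda(f)=\sum_{i=0}^mc_i ,$$
and write $\|\Lambda\|_s$ for the norm of $\Lambda$ on $H^s$. We will prove
$$\|\Lambda\|_\infty\le Cm^{1/2},\qquad\|\Lambda\|_q\le Cm^{1-1/q}2^{m/q},\qquad\|\Lambda\|_p\ge c\,m^{1-1/p}2^{m/p}.\tag{14}$$

The first bound follows from $\sum|c_i|^2\le\|F\|_\infty^2\le\|f\|_\infty^2$.

For the second, we use the theorem of [HO] that restriction to the diagonal is bounded from $H^q(\mathbb D^2)$ to $L^q(\mathbb D,dA)$ for $1\le q<\infty$, where $dA$ is area measure. Applied twice, it gives $\int_{\mathbb D^2}|F|^q\le C\|f\|_q^q$. Let $R_i=\{x:2^{-i-2}<1-|x|<2^{-i-1}\}$. Cauchy's formula gives
$$|c_i|^q\le C2^m\int_{R_i\times R_{m-i}}|F|^q .$$
These sets are disjoint, so $\sum|c_i|^q\le C2^m\|f\|_q^q$. Hölder's inequality gives the second bound.

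For the third, let $\phi_d(z_1,z_2)=\frac1{d+1}\sum_{j=0}^dz_1^jz_2^{d-j}$ and
$$f=\sum_{i=0}^m\phi_{2^i}(z_1,z_2)\,\phi_{2^{m-i}}(z_3,z_4).$$
Then $\Lambda(f)=m+1$. On the torus, $|\phi_d|\le\min\big(1,\frac2{d|z_1-z_2|}\big)$. For integers $a,b\ge1$ consider the set where
$$2^{-a}<\tfrac12|z_1-z_2|\le2^{1-a},\qquad2^{-b}<\tfrac12|z_3-z_4|\le2^{1-b}.$$
Put $k=a+b-m$ and $k_-=\max(-k,0)$. The set has measure at most $C2^{-m-k}$, and on it
$$|f|\le\sum_{i\in\mathbb Z}2^{-(i-a)_+-(m-b-i)_+}=(|k|+3)\,2^{-k_-}.$$
Indeed, the terms equal $2^{-k_-}$ for the $|k|+1$ integers between $a$ and $m-b$, and are halved at each step outside. At most $m+|k|$ pairs $(a,b)$ correspond to a given $k$. Since $p>1$,
$$\|f\|_p^p\le C2^{-m}\sum_{k\in\mathbb Z}(m+|k|)(|k|+3)^p\,2^{-k-pk_-}\le Cm2^{-m}.$$
This proves (14). With $\theta=1-q/p$, we conclude that
$$\frac{\|\Lambda\|_p}{\|\Lambda\|_q^{1-\theta}\,\|\Lambda\|_\infty^\theta}\ge c\,m^{\theta/2}\longrightarrow\infty.\tag{15}$$

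If $\Lambda$ had an extension with norms $O(\|\Lambda\|_q)$ on $L^q$ and $O(\|\Lambda\|_\infty)$ on $L^\infty$, the Riesz–Thorin theorem would contradict (15). This proves the last assertion.

Next, choose an integer $d\ge1$ with $d^{1/q}\approx\|\Lambda\|_q/\|\Lambda\|_\infty$, which is possible since this ratio is at least $1$. The polynomial $h=(d^{-1}\sum_{0\le j<d}z_1^j)^2$ satisfies $\|h\|_s\approx d^{-1/s}$ for $1\le s\le\infty$. The operators $f\mapsto\Lambda(f)h/\|\Lambda\|_\infty$ are therefore bounded on $H^q$ and $H^\infty$ uniformly in $m$, while their norms on $H^p$ are comparable to the quotient in (15). By the closed graph theorem, this is impossible for an interpolation space.

Finally, $K$-closedness would imply $(H^q,H^\infty)_{\theta,p}=H^q\cap L^p=H^p$, which we have just excluded. q.e.d.

We do not know whether $(H^1,H^\infty)$ is $K$-closed on $\mathbb D^3$, nor whether Theorem 1 holds on $\mathbb D^2$.

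On the disc, Jones [J] also proved $[H^1,H^\infty]_\theta=H^p$ for the complex method. It would be natural to expect this on the ball as a consequence of Lemma 2, but it is false. The use of a trace to disprove such a formula appears in Curcă's work on Sobolev spaces [C].

**Proposition 5.** *Let $D$ be the unit ball of $\mathbb C^n$, $n\ge2$. If $1\le q<p<\infty$ and $\theta=1-q/p$, then $[H^q,H^\infty]_\theta\neq H^p$.*

**Proof:** We use the inequality
$$c(n)\int_{\mathbb D}|f(x,0,\dots,0)|^q(1-|x|^2)^{n-2}\,dA(x)\le\|f\|_q^q .$$
It holds for every finite exponent, with equality when $f$ depends only on $z_1$ ([Ru], 1.4.4 and 7.2.4). Let $c_i$ be the coefficient of $z_1^{2^i}$ in $f$. As in the preceding proof,
$$\sum_i2^{-i(n-1)}|c_i|^q\le C\|f\|_q^q,\qquad\sum_i|c_i|^2\le\|f\|_\infty^2 .$$
Complex interpolation gives
$$\big\|(2^{-i(n-1)/p}c_i)_i\big\|_{\ell_s}\le C\|f\|_{[H^q,H^\infty]_\theta},\qquad\frac1s=\frac1p+\frac\theta2 .$$
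For $f=\sum_{i=1}^m2^{i(n-1)/p}z_1^{2^i}$ the left side is $m^{1/s}$. On the other hand, $|f|^p\le C\min\big(2^m,(1-|z_1|)^{-1}\big)^{n-1}$, so $\|f\|_p\le Cm^{1/p}$. Since $s<p$, the two norms are not equivalent. q.e.d.
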